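\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{para}[thm]{--}
\numberwithin{equation}{thm}

\newcommand{\IA}{\mathbb A}
\newcommand{\IC}{\mathbb C}
\newcommand{\IF}{\mathbb F}
\newcommand{\IG}{\mathbb G}
\newcommand{\IP}{\mathbb P}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IS}{\mathbb S}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\bD}{\mathbf D}
\newcommand{\bE}{\mathbf E}
\newcommand{\bM}{\mathbf M}
\newcommand{\bT}{\mathbf T}
\newcommand{\bSH}{\mathbf{SH}}
\newcommand{\bAff}{\mathbf{Aff}}
\newcommand{\one}{\mathbf 1}
\newcommand{\tD}{{}^t\mathbf D}
\newcommand{\tH}{{}^t\!H}
\newcommand{\id}{\mathrm{id}}
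\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\iHom}{\underline{Hom}}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Integral Nori motivic sheaves are higher direct images}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Nori motivic sheaf with integer coefficients on a quasi-projective variety $S$ is isomorphic to $R^nf_\ast\IZ(i)$ for a projective morphism $f\colon X\to S$, and we describe perverse motives in a similar way. An example shows that the cohomology in the other degrees cannot always be removed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and overview}

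Throughout, $k$ is a subfield of $\IC$, varieties are quasi-projective over $k$, and $\bM(k)$ is Nori's abelian category of mixed motives with \emph{integer} coefficients. Its objects are by construction subquotients of sums of motives $H^n(X,Y)(i)$. Fres\'an and Jossen \cite{FJ18} proved that, with rational coefficients, every motive embeds into a motive of this form and is a quotient of another one. Nori's theory also exists over a base. Following work of Arapura \cite{Ara13}, Ivorra and Morel \cite{IM24}, and Tubach \cite{Tub23}, Ruimy and Tubach \cite{RT24} attached to every variety $S$ a triangulated category $\bD(S)$ of integral Nori motives. It has the six operations and two t-structures, whose hearts consist of the \emph{ordinary} and the \emph{perverse motivic sheaves}. For $S=\spec(k)$, both hearts are $\bM(k)$.

We show that neither subobjects nor quotients are needed to describe these categories, even integrally and over an arbitrary base. See Theorem \ref{Thm:Main}.

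\begin{mainthm}
Let $S$ be a variety and let $M$ be an ordinary or a perverse motivic sheaf on $S$ with integer coefficients. There exist integers $N$, $n$, $i$ and a Zariski open subset $U\subseteq \IA^N\times S$ such that the projection $g\colon U\to S$ satisfies
$$H^n(g_!\IZ)(i)\cong M\qquad\text{and}\qquad H^j(g_!\IZ)=0\quad\text{for } j<n,$$
where cohomology is ordinary or perverse accordingly. If $M$ is ordinary, then also
$$M\cong R^nf_\ast\IZ(i)$$
for a projective morphism $f\colon X\to S$. One can take for $X$ two copies of $\IP^N\times S$ glued along a closed subvariety.
\end{mainthm}

\begin{para}
Over a point, the theorem gives an isomorphism $M\cong H^n(\IP^N,Y)(i)$ for every integral motive $M$, with or without torsion. After tensoring with $\IQ$, this contains both halves of the theorem of \cite{FJ18}. Over the affine line, it shows that every \emph{morphism} of motives is, up to a twist, the restriction map from the cohomology of a variety to that of a closed subvariety (Corollary \ref{Cor:Morphisms}).

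Over a general base, the closest earlier results are the following. A rational perverse motive is by its definition in \cite{IM24} a subquotient of the perverse cohomology of an \'etale motive. By \cite{Tub23} and \cite{RT24}, the derived category of motivic sheaves is generated, as a thick subcategory, by twists of motives of smooth $S$-schemes. This last description allows direct summands, and cones of morphisms which are not known to come from geometry. The main theorem removes both. In particular, any sheaf on $S(\IC)$ which is built from $\IZ$ by the six operations and by passing to cohomology sheaves is a single higher direct image under a projective morphism.
\end{para}

\begin{para}
The best conceivable statement would be that every motive is $H^n(X,Y)(i)$ for a pair with no cohomology in any other degree. The main theorem achieves this below degree $n$. The full statement is false: we give in Theorem \ref{Thm:Counter} a motive over $\IQ(t_1,\dots,t_6)$ for which vanishing below degree $n$ forces nonzero cohomology in degree $n+1$ or $n+2$. Another natural refinement would be that effective motives need no Tate twist. We do not settle this, see \ref{Par:Effective}.
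\end{para}

\begin{para}
Here is the idea of the proof. Let $P\to Q$ be a morphism of motivic spectra over $k$ whose cohomology is torsion-free and concentrated in degree zero. The cokernel of $H^0(P)\to H^0(Q)$ is the cohomology of the cone, but the image is not visibly the cohomology of anything. Cramer's rule repairs this. If the map has rank $r$, then its minors of size $r$ define a morphism
$$P^{\otimes(r+1)}\otimes(Q^\vee)^{\otimes r}\longrightarrow P$$
whose image has finite index in the kernel, so that the image becomes a cokernel up to torsion. Levine's rigidity theorem takes care of the torsion. Together with the observation from \cite{FJ18} that Nori's endomorphism algebras are kernels of geometric morphisms, this describes all submotives over a field (Section \ref{Sec:Cramer}).

Constructible sheaves are not dualisable, so Cramer's rule is not available over a base. We use instead the case of a field to lift an arbitrary morphism between Nori realisations, at the cost of tensoring its source with a constant object whose lowest cohomology is $\IZ$ (Section \ref{Sec:Base}). This produces a motivic spectrum with lowest cohomology $M$. To turn it into a variety, we glue algebraic simplices, and then trade direct images for direct images with compact support by means of families of affine quadrics (Section \ref{Sec:Models}).
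\end{para}

\section{Motivic spectra and motivic sheaves}

This section collects the results that we quote. All functors between triangulated categories are derived, and $\fib(u)$ stands for $\cone(u)[-1]$.

\begin{para}
Let $\bT(S)$ be the category of compact objects in the stable motivic homotopy category $\bSH(S)$, with unit $\one$ and Tate twist $\one(1)=\Sigma^\infty(\IP^1,\infty)[-2]$. These categories are stable under the six operations, and if $S$ is smooth, then $A\mapsto A^\vee=\iHom(A,\one)$ is an involution of $\bT(S)$, see \cite{Ayo07}. The category $\bT(k)$ is rigid \cite{Rio05}. The functor $\bT(-)$ is continuous \cite[\S4.3]{CD19}: objects and morphisms spread out from a generic point to a neighbourhood, and descend from $\overline k$ to a finite extension of $k$. Given $f\colon X\to S$ and a closed subvariety $Y\subseteq X$ with open complement $j$, we set
$$h(X,Y)=f_\ast j_!\one\qquad\text{and}\qquad h(X)=f_\ast\one.$$
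The functor $h$ is homotopy invariant and satisfies Mayer--Vietoris for closed covers.
\end{para}

\begin{para}
A \emph{good pair} is a triple $q=(X,Y,n)$ such that $H^\ast(X(\IC),Y(\IC);\IZ)$ is free and concentrated in degree $n$. We write $H_q$ for this group and $P_q=h(X,Y)[n]\in\bT(k)$. Good pairs form a quiver, whose edges are given by morphisms of pairs and by connecting morphisms of triples. An edge $f\colon p\to q$ induces $H_f\colon H_p\to H_q$ and $P_f\colon P_p\to P_q$. The following results are due to Nori, see \cite[Chapter 9]{HMS17}, and \cite{RT24} for finite motives.
\begin{enumerate}
\item[(N1)] The category of effective motives is the colimit, over finite quivers $Q$ of good pairs, of the categories of finitely generated $\End(H|_Q)$-modules. Inverting $\IZ(-1)$ yields $\bM(k)$. The category $\bM(k)\otimes\IQ$ is the tannakian category of rational motives.
\item[(N2)] Every affine variety $Z$ has a finite filtration by closed subvarieties $\varnothing=Z_{-1}\subseteq Z_0\subseteq Z_1\subseteq\cdots\subseteq Z$ such that all $(Z_j,Z_{j-1},j)$ are good pairs.
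\item[(N3)] The absolute Galois group of $k$ acts functorially on $M\otimes\widehat\IZ$, extending its action on \'etale cohomology. This identifies finite motives with finite Galois modules.
\end{enumerate}
\end{para}

\begin{para}
We write $\bD(S)$ for the category $\mathrm{DN}_{\mathrm{gm}}(S,\IZ)$ of \cite{RT24}, and $\IZ$ for its unit. It is defined for schemes of characteristic zero, with no reference to a complex embedding. The first three properties below are taken from \cite{RT24}.
\begin{enumerate}
\item[(S1)] The categories $\bD(S)$ have the six operations. The Betti realisation, with values in constructible complexes of abelian groups on $S(\IC)$, is conservative and commutes with them. If $p$ is a torsor under a vector bundle of rank $r$, then $p_!\IZ\cong\IZ(-r)[-2r]$.
\item[(S2)] There are an ordinary and a perverse t-structure on $\bD(S)$, for which the Betti realisation is t-exact. Pullbacks, including restriction to a generic point, are exact for the ordinary one.
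\item[(S3)] For every subfield $K\subseteq\IC$ we have $\bD(K)=D^b(\bM(K))$, with its standard t-structure. If $\xi$ is a generic point of $S$, then $\bD(k(\xi))$ is the colimit of the categories $\bD(V)$ over the open neighbourhoods $V$ of $\xi$.
\item[(S4)] The Nori realisation $\rho\colon\bT(S)\to\bD(S)$ commutes with the six operations, with restriction to generic points, and with Betti realisations. Over a field, $H^n(\rho\,h(X,Y))$ is Nori's motive $H^n(X,Y)$.
\end{enumerate}
In (S4), the functor $\rho$ is the canonical functor to \'etale motives followed by the realisation of \cite{RT24}. For the compatibility with the six operations see \cite{RT24} and the general criteria of \cite[\S3]{Ayo10}, and for the last assertion see \cite{CG17}. The notation $\bD^{\geq b}$ always refers to the ordinary t-structure.
\end{para}

Two further theorems will be needed to handle torsion.

\begin{thm}[Levine \cite{Lev14}]\label{Thm:Levine}
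Let $K\subseteq\IC$ be algebraically closed, and let $E$ be a compact, effective, torsion object of $\bSH(K)$, with Betti realisation the spectrum $E(\IC)$. Then $\Hom(\one[n],E)\to\pi_n(E(\IC))$ is bijective for all $n$.
\end{thm}

Here \emph{effective} means that $E$ lies in the localising subcategory generated by the suspension spectra of smooth varieties. Every compact object has an effective Tate twist.

\begin{thm}[Balmer and Gallauer \cite{BG23}]\label{Thm:BG}
Every finite-dimensional representation of a finite group over $\IF_p$ has a finite resolution by direct summands of finite-dimensional permutation representations.
\end{thm}

\section{From motivic spectra to varieties}\label{Sec:Models}

In this section we show that, for every compact motivic spectrum $C$, the realisation of $C\oplus C[-1]$ agrees with the compactly supported cohomology of a variety, up to a twist, a shift, and terms of arbitrarily high degree. As a first step, we represent $C\oplus C[-1]$ by a pair of affine varieties.

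\begin{para}
Let $S$ be an affine variety and $\bAff_S$ the category of affine $S$-schemes of finite type. We work in the $\infty$-category of presheaves of spaces on $\bAff_S$, and extend $h$ to a functor on presheaves which sends colimits to limits in $\bSH(S)$. A morphism inverted by $h$ is called an \emph{$h$-equivalence}. Let $\Delta^m$ be the algebraic simplex over $k$, and let $\Sing Z$ be the presheaf $U\mapsto\Hom_S(U\times\Delta^\bullet,Z)$. The morphism $Z\to\Sing Z$ is an $\IA^1$-equivalence, hence an $h$-equivalence, and $\Sing(Z\times\IA^r)\to\Sing Z$ is an equivalence of presheaves. A \emph{finite cell presheaf} is one obtained from the final presheaf $S$ by finitely many pushouts along projections $U\times S^{m-1}\to U$, where $U\in\bAff_S$ and $S^{m-1}$ is a topological sphere, empty for $m=0$.
\end{para}

\begin{lem}\label{Lem:Cells}
For every finite cell presheaf $F$, there exist $Z\in\bAff_S$ and an $h$-equivalence $F\to\Sing Z$.
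\end{lem}

\begin{proof}
For $F=S$ take $Z=S$. Suppose that $F\to\Sing Z$ is given, and that $F'$ is obtained by attaching a cell along $U\times S^{m-1}\to F$. If $m=0$, then $Z\sqcup U$ works for $F'$, so let $m\geq1$. By simplicial approximation, the resulting map $S^{m-1}\to(\Sing Z)(U)$ is represented by a simplicial map
$$L\longrightarrow\Hom_S(U\times\Delta^\bullet,Z),$$
where $L$ is an iterated barycentric subdivision of the boundary of the $m$-simplex. View $L$ as a subcomplex of the full simplex $\Delta[v]$ on its vertices, and let $|L|\subseteq\Delta^v$ be the union of the corresponding faces. Compatible regular functions on the faces of $U\times|L|$ glue. Since $Z$ is affine, our simplicial map thus defines a morphism $\varphi\colon U\times|L|\to Z$. The attaching map, followed by $F\to\Sing Z$, is homotopic to $\Sing(\varphi)\circ\tau_L$, where
$$\tau_L\colon U\times L\longrightarrow\Sing(U\times|L|)$$
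is the tautological map. This map is defined for every subcomplex of $\Delta[v]$. It is an $h$-equivalence for a simplex by homotopy invariance, and so for every subcomplex by Mayer--Vietoris and induction.

As in \cite[\S3]{FJ18}, we make $\varphi$ a closed immersion by adding coordinates. Choose a closed immersion $e\colon U\times|L|\to\IA^r$, and let $Z'$ be the pushout of the closed immersions
$$Z\times\IA^r\xleftarrow{\ (\varphi,e)\ }U\times|L|\longrightarrow U\times\Delta^v.$$
It belongs to $\bAff_S$. Since $\Sing(Z\times\IA^r)\simeq\Sing Z$, the diagram $F\leftarrow U\times L\to U\times\Delta[v]$ maps to $\Sing$ of the displayed diagram by termwise $h$-equivalences. The induced morphism $F'\to\Sing Z'$ is an $h$-equivalence by Mayer--Vietoris.
\end{proof}

\begin{prop}\label{Pro:AffinePair}
Let $S$ be smooth and affine, and let $C\in\bT(S)$. There exist integers $N,n,i$ and a closed subvariety $Z\subseteq\IA^N_S$, which has a section over $S$, such that
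$$C\oplus C[-1]\cong h(\IA^N_S,Z)(i)[n].$$
\end{prop}

\begin{proof}
Consider presheaves of spectra on smooth affine $S$-schemes. Call such a presheaf finite if it is a finite iterated extension of shifts of representable ones, and let $\lambda$ be the canonical functor to $\bSH(S)$. The $S^1$-stable motivic category is the quotient of this presheaf category by the localising subcategory generated by a set of finite presheaves, which express homotopy invariance and affine Nisnevich excision \cite[\S\S2--3]{AHW17}. By \cite{Nee92}, its compact objects form the idempotent completion of the corresponding Verdier quotient of finite presheaves. Moreover, $\bT(S)$ is the colimit of copies of this category of compact objects along the Tate twist \cite[\S2]{Rob15}.

Hence some twist $C^\vee(i)$ is cut out of an object $\lambda(F_0)$ by an idempotent $e$, where $F_0$ is finite and $e$ comes from an endomorphism of $F_0$ in the Verdier quotient. Following Thomason, we take the cone of $1-e$. It is represented by a finite presheaf $F_1$ with $\lambda(F_1)\cong(C^\vee\oplus C^\vee[1])(i)$. Therefore
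$$\lambda(F_1)^\vee(i)\cong C\oplus C[-1].$$

Each attaching map of $F_1$ is an element of a stable homotopy group, so it exists unstably after enough suspensions. A shift $F_1[n']$ is thus the suspension spectrum of a finite cell presheaf $F$ with smooth cells, pointed by $S$. We regard $F$ as a presheaf on $\bAff_S$ by left Kan extension. Since $(\Sigma^\infty_+U)^\vee=h(U)$ functorially in the smooth $S$-scheme $U$, we get
$$\lambda(F_1[n'])^\vee\cong\cone(h(S)\to h(F)).$$
Choose $Z$ as in Lemma \ref{Lem:Cells}, and embed it into some $\IA^N_S$. It has a section because $F$ is pointed, and the cone above is $h(\IA^N_S,Z)[1]$.
\end{proof}

\begin{defn}
Let $S$ be any variety. An object $K$ of $\bD(S)$ is \emph{approximable} if, for every integer $b$, there exist a morphism of varieties $g\colon U\to S$, integers $n$ and $i$, and a morphism
\begin{equation}\label{Eqn:Approx}
K\longrightarrow g_!\IZ(i)[n]
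\end{equation}
whose cone lies in $\bD^{\geq b}$.
\end{defn}

\begin{lem}\label{Lem:Closure}
Approximable objects are stable under shifts, twists, tensor products, and the functors $f^\ast$ and $f_!$. In \eqref{Eqn:Approx}, one can always arrange that $U$ is open in some $\IA^N_S$ and $n$ is odd. Alternatively, one can arrange that $U$ is affine and $g$ is smooth of pure relative dimension.
\end{lem}

\begin{proof}
Shifts and twists are clear. For $f^\ast$ use exactness and base change, and for $f_!$ use left exactness. Let $K\to L$ and $K'\to L'$ be approximations with cones $J$ and $J'$ in $\bD^{\geq b}$. The cone of their tensor product is an extension of $L\otimes J'$ by $J\otimes K'$. For large $b$, the objects $L$ and $K'$ lie in $\bD^{\geq c}$ with $c$ independent of $b$, so this cone lies in $\bD^{\geq b+c-1}$. By the K\"unneth formula, $L\otimes L'$ has the required shape.

For the remaining assertions we modify $U$ in two ways. First, we can replace $U$ by an affine variety which is a torsor under a vector bundle of constant rank $r$ over $U$, see \cite[Lemme 1.5]{Jou73}. By (S1), this replaces $(n,i)$ by $(n+2r,i+r)$. Secondly, if $U$ is affine, we can embed it as a closed subvariety of $\IA^N_S$ with $N$ large. Let $g'$ be the projection of the complement to $S$. The connecting morphism $g_!\IZ\to g'_!\IZ[1]$ has cone $\IZ(-N)[1-2N]$, so we can replace $(g,n)$ by $(g',n+1)$. Performing both steps makes $U$ open in $\IA^N_S$ and changes the parity of $n$; we do so once or twice. A further application of the first step gives the last assertion.
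\end{proof}

\begin{lem}\label{Lem:Quadric}
Let $D$ be a smooth divisor in a smooth variety $T$, and let $j$ be the inclusion of its complement. Then $j_\ast\IZ$ is approximable.
\end{lem}

\begin{proof}
Let $s$ be the canonical section of the line bundle $\mathcal L=\mathcal O(D)$ and let $\iota\colon D\to T$ be the inclusion. For $m\geq2$, consider the family of affine quadrics
$$W=\big\{(t,x,y)\ \big|\ t\in T,\ x\in\IA^m,\ y\in\mathcal L_t^{\oplus m},\ x_1y_1+\cdots+x_my_m=s(t)\big\},$$
with projection $w\colon W\to T$, and set $K=w_!\IZ$. Away from $D$, the variety $W$ is a torsor under a vector bundle of rank $m-1$ over $(T\setminus D)\times(\IA^m\setminus\{0\})$. This yields a triangle
\begin{equation}\label{Eqn:QuadricTriangle}
\IZ(1-m)[1-2m]\longrightarrow j^\ast K\longrightarrow\IZ(1-2m)[2-4m].
\end{equation}

We claim that $\iota^!K\in\bD^{\geq4m}$. This can be checked locally and on Betti realisations. Near a point of $D$, the section $s$ is a smooth morphism to $\IA^1$, and $\iota^!$ commutes with smooth pullback. We may therefore assume that $T=\IA^1$, $D=\{0\}$ and $W=\IA^{2m}$. For a local system $\mathcal V$ on $\IC^\times$ we have $R\Gamma_c(\IC,j_\ast\mathcal V)=0$, because $\IC^\times$ deformation retracts onto the exterior of any disc around $0$. The triangle $\iota_\ast\iota^!K\to K\to j_\ast j^\ast K$ then gives
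$$\iota^!K=R\Gamma_c(\IC,K)=R\Gamma_c(\IC^{2m},\IZ)=\IZ[-4m],$$
which proves the claim.

By the claim and \eqref{Eqn:QuadricTriangle}, both morphisms
$$K\longrightarrow j_\ast j^\ast K\longleftarrow j_\ast\IZ(1-m)[1-2m]$$
induce isomorphisms on cohomology in degrees at most $4m-3$. The object on the right is concentrated in degrees $2m-1$ and $2m\leq4m-3$, so it is the truncation $\tau^{\leq4m-3}K$. We obtain a morphism $j_\ast\IZ\to K(m-1)[2m-1]$ with cone in $\bD^{\geq2m-1}$, and $m$ is arbitrary.
\end{proof}

\begin{thm}\label{Thm:Approx}
For every variety $S$ and every $C\in\bT(S)$, the object $\rho(C\oplus C[-1])$ is approximable.
\end{thm}

\begin{proof}
Choose a closed immersion $\iota$ of $S$ into an open subset of a projective space. Since $C\cong\iota^\ast\iota_\ast C$, Lemma \ref{Lem:Closure} allows us to assume that $S$ is smooth and irreducible. Let $p\colon\widetilde S\to S$ be a torsor under a vector bundle with $\widetilde S$ affine. Then $C\cong p_\ast p^\ast C$. By Proposition \ref{Pro:AffinePair} applied to $p^\ast C$, it suffices to show that $\rho\,h(X,Z)$ is approximable whenever $X$ is a smooth irreducible variety with a morphism to $S$, and $Z\subsetneq X$ is closed.

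Compactify $X$ over $S$ and resolve singularities. We find a smooth variety $\overline X$, a projective morphism $\overline f\colon\overline X\to S$, and a strict normal crossings divisor $D+Y$ on $\overline X$ with complement $X\setminus Z$, such that $\overline X\setminus D$ is proper over $X$. Let $u$ and $v$ be the inclusions of the complements of $D$ and of $Y$. Then
$$\rho\,h(X,Z)\cong\overline f_!\,u_\ast u^\ast v_!\IZ.$$
Let $u_1,\dots,u_r$ be the inclusions of the complements of the components of $D$. Adjunction provides a morphism
$$v_!\IZ\otimes u_{1\ast}\IZ\otimes\cdots\otimes u_{r\ast}\IZ\longrightarrow u_\ast u^\ast v_!\IZ.$$
Its Betti realisation is an isomorphism, by the K\"unneth formula in a polydisc on which $D+Y$ is a union of coordinate hyperplanes. So it is an isomorphism, and we conclude by Lemmas \ref{Lem:Quadric} and \ref{Lem:Closure}.
\end{proof}

\section{Cramer's rule and submotives}\label{Sec:Cramer}

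We now work over the field $k$ and write $H^j(A)$ for the motive $H^j(\rho A)$. The goal of this section is to realise arbitrary submotives by morphisms in $\bT(k)$.

\begin{defn}
An object $A$ of $\bT(k)$ is \emph{connective} if $H^j(A)=0$ for $j>0$. It is \emph{good} if $H^j(A)=0$ for $j\neq0$ and $H^0(A)$ is torsion-free. A submotive of $H^0(A)$ is \emph{geometric} if it is the image of $H^0(P)$ under a morphism $P\to A$ in $\bT(k)$ with $P$ good.
\end{defn}

Good objects are stable under twists, extensions, tensor products and duals, and $H^0$ commutes with tensor products and duals of good objects. A finite sum of geometric submotives is geometric.

\begin{lem}\label{Lem:Cover}
For every connective $A$, there exist a good pair $q$ and a morphism $P_q(i)\to A$ which is surjective on $H^0$.
\end{lem}

\begin{proof}
By Proposition \ref{Pro:AffinePair}, we can write $A[1]\oplus A\cong h(\IA^N,Z)(i)[n+1]$ with $Z$ nonempty. If $n<0$, then $H^0(A)=0$ and there is nothing to prove. Otherwise, $H^j(Z)=0$ for $j>n$. Choose a filtration of $Z$ as in (N2). The cohomology of $(Z,Z_{n-1})$ is computed by the part in degrees $j\geq n$ of the cellular complex with terms $H^j(Z_j,Z_{j-1})$. Hence $q=(Z,Z_{n-1},n)$ is a good pair, and $H_q\to H^n(Z)$ is surjective. The composite
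$$P_q(i)\longrightarrow h(Z)(i)[n]\longrightarrow h(\IA^N,Z)(i)[n+1]\longrightarrow A$$
is as required.
\end{proof}

The formula in the next lemma is that of the second differential of the Buchsbaum--Rim complex \cite{BR64}.

\begin{lem}\label{Lem:Cramer}
Let $f\colon P\to Q$ be a morphism of good objects such that $\varphi=H^0(f)$ has rank $r$. There exists a morphism
$$c\colon P^{\otimes(r+1)}\otimes(Q^\vee)^{\otimes r}\longrightarrow P$$
such that the image of $H^0(c)$ is a subgroup of finite index in $\ker\varphi$.
\end{lem}

\begin{proof}
Define $c$ as follows: apply the alternating sum of all permutations of the factors of $P^{\otimes(r+1)}$, apply $f$ to the last $r$ factors, and pair these with the $r$ copies of $Q^\vee$. On underlying abelian groups,
$$c(v_0\otimes\cdots\otimes v_r\otimes\xi_1\otimes\cdots\otimes\xi_r)=\sum_\sigma\sgn(\sigma)\Big(\prod_{a=1}^r\xi_a(\varphi v_{\sigma(a)})\Big)v_{\sigma(0)}.$$
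For any linear form $\xi_0$ on $H^0(Q)$, the value of $\xi_0\circ\varphi$ on this element is the determinant of $(\xi_a(\varphi v_b))_{0\leq a,b\leq r}$. It vanishes because $\varphi$ has rank $r$. So the image of $H^0(c)$ lies in $\ker\varphi$. Now choose $v_1,\dots,v_r$ and $\xi_1,\dots,\xi_r$ such that $\delta=\det(\xi_a(\varphi v_b))_{1\leq a,b\leq r}$ is nonzero. For $v_0\in\ker\varphi$, the displayed element equals $\delta v_0$.
\end{proof}

We do not claim that $f\circ c$ vanishes in $\bT(k)$, and this will not be needed.

\begin{lem}\label{Lem:Torsion}
If $C$ is connective, then every finite submotive $T\subseteq H^0(C)$ is geometric.
\end{lem}

\begin{proof}
After a twist, we may assume that $C$ is effective. The finite spectrum $C(\IC)$ has no homology in negative degrees, so $\pi_0(C(\IC))=H^0(C)$ by the Hurewicz theorem. Let $x\in T$ have order $m$, and let $C/m$ be the cone of multiplication by $m$. Then $x$ is the boundary of an element of $\pi_1((C/m)(\IC))$. By Theorem \ref{Thm:Levine}, this element comes from a morphism $\one[1]\to C/m$ over the algebraic closure of $k$ in $\IC$. Its boundary is a morphism $\one\to C$ which realises to $x$ and is defined over a finite extension $k'\subseteq\IC$ of $k$. By adjunction we get a morphism
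$$Q_x=\Sigma^\infty_+\spec(k')\longrightarrow C$$
in $\bT(k)$. The object $Q_x$ is good, and $H^0(Q_x)$ is free on the set of $k$-embeddings of $k'$ into $\IC$. One basis vector is sent to $x$. By (N3), the others are sent to Galois conjugates of $x$, which lie in $T$. Now take the sum over all $x\in T$.
\end{proof}

\begin{prop}\label{Pro:Submotives}
If $A$ is connective, then every submotive $M\subseteq H^0(A)$ is geometric.
\end{prop}

\begin{proof}
By Lemma \ref{Lem:Cover}, and after replacing $M$ with its preimage, we may assume that $A=P_q(i)$. The statement is invariant under twists, and $P_q(-1)$ is the object attached to the product of $q$ with the good pair $(\IG_m,\{1\},1)$. By (N1), we may therefore assume that $A=P_{q_0}$ and that $M\subseteq H_{q_0}$ is stable under $R=\End(H|_Q)$, for a finite quiver $Q$ of good pairs containing $q_0$.

We first find a geometric submotive of finite index in $M$. Let $H_q^\ast$ be the abelian group dual to $H_q$, so that $H_p^\ast\otimes P_q$ is a finite direct sum of copies of $P_q$. Consider the morphism of good objects
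$$B=\bigoplus_{q\in Q}H_q^\ast\otimes P_q\longrightarrow\bigoplus_{f\colon p\to q}H_p^\ast\otimes P_q$$
whose component at the edge $f$ is the difference of $H_f^\ast\otimes\id$ on the summand $q$ and $\id\otimes P_f$ on the summand $p$. On $H^0$ it sends a family of endomorphisms $(e_q)$ to $(e_qH_f-H_fe_p)$, so its kernel is $R$; compare \cite[\S6]{FJ18}. By Lemma \ref{Lem:Cramer}, some subgroup $R'$ of finite index in $R$ is a geometric submotive of $H^0(B)$. Evaluation at an element $v\in M$ defines a morphism $B\to P_{q_0}$, which sends $R'$ onto a subgroup of finite index in $Rv\subseteq M$. Letting $v$ run through generators of $M$, we get a good object $P'$ and a morphism $P'\to A$ whose image $M'$ on $H^0$ has finite index in $M$.

The cone $C$ of $P'\to A$ is connective, and $H^0(C)=H^0(A)/M'$. By Lemma \ref{Lem:Torsion}, there is a good object $P''$ and a morphism $P''\to C$ with image $M/M'$ on $H^0$. Let $P$ be the fibre of the composite $P''\to C\to P'[1]$. Then $P$ is good, and the triangle $P'\to P\to P''$ maps to the triangle $P'\to A\to C$. The image of $H^0(P)$ in $H^0(A)$ contains $M'$ and maps onto $M/M'$ in $H^0(C)$. Hence it equals $M$.
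\end{proof}

\begin{cor}\label{Cor:Efface}
Every motive $M$ is a quotient of $H^0(P)$ for some good $P$. Moreover, given a good object $P$ and a morphism $u\colon\rho P\to M[m]$ with $m\geq1$, there is a morphism of good objects $g\colon P'\to P$ which is surjective on $H^0$ and satisfies $u\circ\rho(g)=0$.
\end{cor}

\begin{proof}
By (N1), every motive is a subquotient of $H^0$ of a good object, so the first assertion follows from Proposition \ref{Pro:Submotives}. By (S3), the morphism $u$ is a Yoneda extension class of positive degree, so it is killed by an epimorphism of motives $M_1\to H^0(P)$. Write $M_1$ as a quotient of $H^0(P_1)$ with $P_1$ good. The graph of the composite $H^0(P_1)\to H^0(P)$ is a submotive of $H^0(P_1\oplus P)$, hence the image of $H^0(P')$ for a morphism $P'\to P_1\oplus P$ with $P'$ good. Let $g$ be its second component. Then $H^0(g)$ is surjective and factors through $M_1$.
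\end{proof}

\begin{prop}\label{Pro:Factor}
Let $A\in\bT(k)$, let $M$ be a motive, and let $u\colon\rho A\to M$ be a morphism in $\bD(k)$. There exist a connective object $C$, a morphism $g\colon A\to C$ in $\bT(k)$, and a morphism $v\colon\rho C\to M$, such that $u=v\circ\rho(g)$ and $H^0(v)$ is an isomorphism.
\end{prop}

\begin{proof}
We may replace $A$ by the target of any morphism $A\to A'$ along whose realisation $u$ extends. Suppose that the largest $m$ with $H^m(A)\neq0$ is positive. By Lemma \ref{Lem:Cover}, there is a morphism $P[-m]\to A$ which is surjective on $H^m$, with $P$ good. By Corollary \ref{Cor:Efface}, we can arrange that $u$ vanishes on $\rho P[-m]$. Then $u$ extends to the realisation of the cone, and this cone has no cohomology in degrees $\geq m$. By induction we may assume that $A$ is connective.

After adding a good direct summand to $A$, we may also assume that $H^0(u)$ is surjective. By Proposition \ref{Pro:Submotives}, its kernel is the image of $H^0(P)$ for a morphism $P\to A$ with $P$ good. The composite $\rho P\to M$ is a morphism in the heart, and it is zero. So $u$ extends to the realisation of the cone $C$ of $P\to A$, which is connective and satisfies $H^0(C)\cong M$.
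\end{proof}

\section{Lifting morphisms over a base}\label{Sec:Base}

Let $S$ be a variety with structure morphism $a\colon S\to\spec(k)$. We fix one of the two t-structures on $\bD(S)$ and indicate it by a superscript $t$. In both cases $\bD^{\geq b}\subseteq\tD^{\geq b}$. Moreover, $j^\ast$ and $j_\ast$ preserve $\tD^{\geq0}$ for an open immersion $j$, and so do $\iota^!$ and $\iota_\ast$ for a closed immersion $\iota$. The following proposition is our substitute for fullness of $\rho$. The reduction to the base field at the start of its proof is in the spirit of Tubach's description of Nori motives as modules \cite[\S4]{Tub23}.

\begin{prop}\label{Pro:Fibre}
Let $A,B\in\bT(S)$ with $\rho A\in\tD^{\geq0}$, and let $u\colon\rho A\to\rho B$ be any morphism in $\bD(S)$. There exist $C\in\bT(S)$ and a morphism $\fib(u)\to\rho C$ with cone in $\tD^{\geq1}$.
\end{prop}

\begin{proof}
Set $F=a_\ast\iHom(A,B)\in\bT(k)$ and let $\mathrm{ev}\colon A\otimes a^\ast F\to B$ be the evaluation. By (S4) and adjunction, there is a morphism $u'\colon\IZ\to\rho F$ with $u=\rho(\mathrm{ev})\circ(\id\otimes a^\ast u')$. Apply Proposition \ref{Pro:Factor} to the dual morphism $\rho(F^\vee)\to\IZ$, and dualise back. We obtain a morphism $g\colon E\to F$ in $\bT(k)$ and a factorisation
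$$u'\colon\IZ\xrightarrow{\ \eta\ }\rho E\xrightarrow{\ \rho(g)\ }\rho F,$$
where $J=\cone(\eta)$ is the dual of an object of $\bD^{\leq-1}(k)$. The Betti realisation of $J$ is thus a bounded complex of finitely generated free abelian groups placed in degrees $\geq1$. It follows that $\rho A\otimes a^\ast J$ lies in $\tD^{\geq1}$.

Put $\widetilde u=\mathrm{ev}\circ(\id\otimes a^\ast g)\colon A\otimes a^\ast E\to B$ and $C=\fib(\widetilde u)$. Since $u=\rho(\widetilde u)\circ(\id\otimes a^\ast\eta)$, the octahedral axiom gives a morphism $\fib(u)\to\rho C$ with cone $\rho A\otimes a^\ast J$.
\end{proof}

\begin{para}
Let $\bE(S)\subseteq\tD^{\geq0}(S)$ be the class of direct summands of finite iterated extensions of objects $\rho C$, where $C\in\bT(S)$ and $\rho C\in\tD^{\geq0}$. An extension of direct summands is a direct summand of an extension. Therefore $\bE(S)$ is stable under extensions, as well as under direct summands and the shift $[-1]$. Membership in $\bE(S)$ is witnessed by finitely many objects and morphisms, which will allow us to spread it out from generic points.
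\end{para}

\begin{lem}\label{Lem:GenerationField}
We have $\bE(k)=\bD^{\geq0}(k)$.
\end{lem}

\begin{proof}
By d\'evissage, it is enough to show that $\bE(k)$ contains every motive $M$ which is either killed by a prime $p$ or torsion-free.

In the first case, $M$ is a representation of a finite Galois group over $\IF_p$, by (N3). Theorem \ref{Thm:BG}, applied to the contragredient representation, gives an exact sequence $0\to M\to M^0\to\cdots\to M^d\to0$ in which each $M^j$ is a direct summand of a permutation representation. A permutation representation is the realisation of the cone of multiplication by $p$ on $h(X)$, for a finite \'etale $k$-scheme $X$. Hence the $M^j$ belong to $\bE(k)$, and so does $M$.

Now let $M$ be torsion-free, so that its dual $M^\vee$ is a motive too. By Corollary \ref{Cor:Efface} and Proposition \ref{Pro:Submotives}, there is a morphism of good objects $P_1\to P_0$ with cokernel $M^\vee$ on $H^0$. Repeated use of Lemma \ref{Lem:Cramer} continues it to a sequence $\cdots\to P_2\to P_1\to P_0$. Setting $I^j=H^0(P_j^\vee)$, we get a complex of motives
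$$0\longrightarrow M\longrightarrow I^0\longrightarrow I^1\longrightarrow I^2\longrightarrow\cdots$$
which becomes exact after tensoring with $\IQ$. By the shape of the objects in Lemma \ref{Lem:Cramer}, the rational complex lies in the tannakian subcategory generated by $I^0$ and $I^1$. This is the category of representations of a linear algebraic group $G$ over $\IQ$, and its cohomological dimension is at most $\dim G$.

Choose $d>\dim G$ and let $I$ be the complex $I^0\to\cdots\to I^d$, which belongs to $\bE(k)$. Rationally, the cone of the augmentation $\alpha\colon M\to I$ is a representation of $G$ placed in degree $d$. Since $\Ext_G^{d+1}$ vanishes, $\alpha$ has a rational retraction. We have $D^b(\bM(k))\otimes\IQ\simeq D^b(\bM(k)\otimes\IQ)$, see \cite[Appendix B]{BK16}. So there exist $\beta\colon I\to M$ and an integer $m\geq1$ with $\beta\alpha=m$. Let $I'$ be the fibre of $(\beta,-m)\colon I\oplus M\to M$. It is an extension of $I$ by $(M/mM)[-1]$, hence lies in $\bE(k)$ by the first case. The morphism $(\alpha,\id)\colon M\to I\oplus M$ lifts to $I'$, and the projection to $M$ is a retraction of the lift. Thus $M$ is a direct summand of $I'$.
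\end{proof}

\begin{prop}\label{Pro:Generation}
For every variety $S$ we have $\bE(S)=\tD^{\geq0}(S)$.
\end{prop}

\begin{proof}
We use noetherian induction. Let $K\in\tD^{\geq0}(S)$ and let $\xi$ be a generic point of $S$. Set $e=0$ in the ordinary case and $e=\dim\overline{\{\xi\}}$ in the perverse case. An object $L$ defined near $\xi$ lies in $\tD^{\geq0}$ on some neighbourhood of $\xi$ if and only if $L_\xi\in\bD^{\geq-e}(k(\xi))$. This follows from (S2) and (S3), because on a small smooth neighbourhood of $\xi$ the Betti realisation of $L$ has locally constant cohomology sheaves.

The field $k(\xi)$ admits an embedding into $\IC$, not necessarily over $k$, so Lemma \ref{Lem:GenerationField} applies to it. Hence $K_\xi$ is a direct summand of an iterated extension of finitely many objects $\rho C$ in $\bD^{\geq-e}(k(\xi))$. By continuity of $\bT$ and $\bD$, there is an open neighbourhood $j\colon V\to S$ of $\xi$ with $j^\ast K\in\bE(V)$. Let $\iota\colon Z\to S$ be its complement. By induction, $\iota^!K\in\bE(Z)$. The functors $j_\ast$ and $\iota_\ast$ commute with $\rho$ and preserve $\tD^{\geq0}$, so they preserve $\bE$. The triangle $\iota_\ast\iota^!K\to K\to j_\ast j^\ast K$ shows that $K\in\bE(S)$.
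\end{proof}

\begin{thm}\label{Thm:Lift}
For every $K\in\tD^{\geq0}(S)$, there exist $C\in\bT(S)$ and a morphism $K\to\rho C$ with cone in $\tD^{\geq1}$.
\end{thm}

\begin{proof}
We first prove the weaker statement in which the cone is only required to lie in $\tD^{\geq0}$. This statement passes to direct summands. By Proposition \ref{Pro:Generation} we may thus assume that $K$ is an iterated extension of objects $\rho C$ in $\tD^{\geq0}$, and we argue by induction on their number, starting from $K=0$. Write $K$ as the fibre of a morphism $\delta\colon\rho A\to K'[1]$, where $\rho A\in\tD^{\geq0}$ and where we already have $\gamma\colon K'\to\rho C'$ with cone in $\tD^{\geq0}$. Set $u=\gamma[1]\circ\delta$. The octahedral axiom and Proposition \ref{Pro:Fibre} give morphisms
$$K\longrightarrow\fib(u)\longrightarrow\rho C.$$
The cone of the first is $\cone(\gamma)$, and the cone of the second lies in $\tD^{\geq1}$. This proves the weaker statement.

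Applying it twice, we obtain triangles $K\to\rho C_0\to K_1$ and $K_1\to\rho C_1\to K_2$ with all terms in $\tD^{\geq0}$. Let now $u$ be the composite $\rho C_0\to K_1\to\rho C_1$. There is a morphism $K\to\fib(u)$ with cone $K_2[-1]\in\tD^{\geq1}$. Composing it with the morphism $\fib(u)\to\rho C$ of Proposition \ref{Pro:Fibre} proves the theorem.
\end{proof}

\section{The isomorphism question for motivic sheaves}

We now combine Theorems \ref{Thm:Lift} and \ref{Thm:Approx} to prove the main theorem. We then draw two consequences over a field, and show that the vanishing statement cannot be extended to the degrees above $n$.

\begin{thm}\label{Thm:Main}
Let $M$ be in the heart of the ordinary or the perverse t-structure on $\bD(S)$. There exist an open subset $U\subseteq\IA^N_S$ with projection $g\colon U\to S$, an odd integer $n$, and an integer $i$, such that $\tH^n(g_!\IZ)(i)\cong M$ and $\tH^j(g_!\IZ)=0$ for $j<n$.

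Let $X$ be obtained by gluing two copies of $\IP^N_S$ along the complement $Y$ of $U$. Then $f\colon X\to S$ is projective, and in the ordinary case $R^nf_\ast\IZ(i)\cong M$.
\end{thm}

\begin{proof}
By Theorem \ref{Thm:Lift}, there is a morphism $M\to\rho C$ with cone in $\tD^{\geq1}$. In particular $\rho C\in\tD^{\geq0}$. Theorem \ref{Thm:Approx} and Lemma \ref{Lem:Closure} provide an open subset $U$, an odd $n$, and morphisms
$$M\longrightarrow\rho C\longrightarrow\rho C\oplus\rho C[-1]\longrightarrow g_!\IZ(i)[n]$$
whose three cones lie in $\tD^{\geq1}$. The same then holds for the composite, which is the first assertion.

The variety $X$ is finite over $\IP^N_S$, hence projective over $S$. The first copy of $\IP^N_S$ is a retract of $X$, and its complement is $U$. The localisation triangle therefore splits, and
\begin{equation}\label{Eqn:Double}
f_\ast\IZ\cong g_!\IZ\oplus\bigoplus_{j=0}^N\IZ(-j)[-2j].
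\end{equation}
Since $n$ is odd, only the first summand contributes to $R^nf_\ast\IZ$.
\end{proof}

\begin{cor}\label{Cor:Field}
Every motive $M\in\bM(k)$ is isomorphic to a Tate twist of a motive of each of the following kinds:
\begin{enumerate}
\item $H^n(\IP^N,Y)$, where $H^j(\IP^N,Y)=0$ for $j<n$;
\item $H^n(X)$, where $X$ is projective;
\item $H^n(U)$, where $U$ is smooth and affine.
\end{enumerate}
\end{cor}

\begin{proof}
The first two are Theorem \ref{Thm:Main} over a point. For the third, Theorem \ref{Thm:Lift} gives $C\in\bT(k)$ with $H^0(C)\cong M$ and $H^{-1}(C)=0$. Apply Theorem \ref{Thm:Approx} and Lemma \ref{Lem:Closure} to $C^\vee[1]$. We get a morphism $\rho(C^\vee[1]\oplus C^\vee)\to g_!\IZ(i)[n]$ with cone in $\bD^{\geq2}$, where $U$ is smooth and affine of pure dimension $d$. By Poincar\'e duality, its dual is a morphism
$$g_\ast\IZ(d-i)[2d-n]\longrightarrow\rho(C[-1]\oplus C)$$
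with fibre in $\bD^{\leq-1}$. It induces an isomorphism $H^{2d-n}(U)(d-i)\cong M$.
\end{proof}

\begin{cor}\label{Cor:Morphisms}
Every morphism $\varphi\colon M\to M'$ in $\bM(k)$ is isomorphic to a restriction map $H^n(X)(i)\to H^n(X_1)(i)$, where $X\to\IA^1$ is projective and $X_1$ is its fibre over $1$.
\end{cor}

\begin{proof}
Let $a$ be the structure morphism of $\IA^1$ and $\iota$ the inclusion of the origin. Let $\mathcal M$ be the kernel of the epimorphism of ordinary motivic sheaves $a^\ast M'\oplus\iota_\ast M\to\iota_\ast M'$ given by restriction and $-\varphi$. Then $a_\ast\mathcal M$ is the graph of $\varphi$, which we identify with $M$. The stalk of $\mathcal M$ at $1$ is $M'$, and the restriction map from $a_\ast\mathcal M$ to this stalk is $\varphi$. Apply Theorem \ref{Thm:Main} to $\mathcal M$. The constant summands in \eqref{Eqn:Double} contribute to the cohomology of $X$ and $X_1$ only in even degrees, and $g_!\IZ$ has no cohomology below degree $n$. Therefore $H^n(X)(i)=H^0(a_\ast\mathcal M)$, compatibly with restriction to the fibre over $1$.
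\end{proof}

\begin{para}
Asking for a pair whose only cohomology is a given motive is an algebraic version of Steenrod's problem on equivariant Moore spaces, which Carlsson answered in the negative \cite{Car81}. Our counterexample combines a classical property of the mod $2$ Moore spectrum with a module which does not lift modulo $4$, of the kind found by Hochster \cite{Hoc75}.

Let $t_1,\dots,t_6\in\IC$ be algebraically independent and set $k=\IQ(t_1,\dots,t_6)$. Let $G\cong(\IZ/2)^6$ be the Galois group of $k(\sqrt{t_1},\dots,\sqrt{t_6})$ over $k$, with its standard generators $\gamma_a$. Writing $x_a=\gamma_a-1$, we have $\IF_2[G]=\IF_2[x_1,\dots,x_6]/(x_1^2,\dots,x_6^2)$. Set
$$s=x_1x_2+x_3x_4+x_5x_6\qquad\text{and}\qquad V=\IF_2[G]/(s).$$
By (N3), the Galois module $M=\Hom(V,\IF_2)$ is a motive over $k$.
\end{para}

\begin{thm}\label{Thm:Counter}
Let $(X,Y)$ be a pair of varieties over this field $k$ such that $H^n(X,Y)(i)\cong M$ and $H^j(X,Y)=0$ for $j<n$. Then $H^{n+1}(X,Y)$ or $H^{n+2}(X,Y)$ is nonzero.
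\end{thm}

\begin{proof}
Suppose that both groups vanish. Tate twists do not change a Galois module killed by $2$, so $H^n(X,Y)\cong M$. Spread $(X,Y)$ out to a family of pairs over a dense open subset $B$ of $\IG_{m,\IQ}^6$. After shrinking $B$, the family is topologically locally trivial over $B(\IC)$, see \cite[Corollaire 5.1]{Ver76}. By comparison with \'etale cohomology, we may also assume that the monodromy acts on $M$ through
$$\pi_1(B(\IC))\longrightarrow\pi_1((\IC^\times)^6)=\IZ^6\longrightarrow G.$$
Take a nonzero polynomial which vanishes on the complement of $B$, and choose radii $r_a$ for which one of its terms exceeds the sum of the absolute values of the others. The torus $\{|z_a|=r_a\}$ then lies in $B(\IC)$, and its fundamental group maps isomorphically onto $\IZ^6$.

Let $z$ be a point of this torus, and let $F$ be the cofibre of $\Sigma^\infty_+Y_z(\IC)\to\Sigma^\infty_+X_z(\IC)$, desuspended $n-1$ times. The group $\IZ^6$ acts on $F$ in the stable homotopy category. By universal coefficients, $F$ is connective, $H_0(F)\cong V$ equivariantly, and $H_1(F)=H_2(F)=0$. Thus $\pi_0F=V$, and Whitehead's exact sequence
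$$H_2(F)\longrightarrow\pi_0F/2\xrightarrow{\ \eta\ }\pi_1F\longrightarrow H_1(F)$$
shows that the Hopf map $\eta$ induces an isomorphism $V\cong\pi_1F$. Let $\IS/2$ be the Moore spectrum. The $\IZ^6$-module $\widetilde V=[\IS/2,F]$ sits in an exact sequence
$$0\longrightarrow\pi_1F\longrightarrow\widetilde V\longrightarrow V\longrightarrow0.$$
Twice the identity of $\IS/2$ is the composite $\IS/2\to\Sigma\IS\xrightarrow{\eta}\IS\to\IS/2$. Hence multiplication by $2$ on $\widetilde V$ is the composite $\widetilde V\to V\cong\pi_1F\to\widetilde V$. Its kernel and its image both equal the kernel of $\widetilde V\to V$.

An element of $\IZ[\IZ^6]$ which kills $V$ maps $\widetilde V$ into $2\widetilde V$, so a product of two such elements kills $\widetilde V$. Lift $x_a$ and $s$ to $\IZ[\IZ^6]$ by the same formulas. Then $s^2$, $x_1^2x_2^2$, $x_3^2x_4^2$ and $x_5^2x_6^2$ kill $\widetilde V$. Expanding $s^2$, we see that $2e$ kills $\widetilde V$, where
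$$e=x_1x_2x_3x_4+x_1x_2x_5x_6+x_3x_4x_5x_6.$$
So $e\widetilde V$ lies in the kernel of $\widetilde V\to V$. This means that $e$ kills $V$, that is, $e$ is a multiple of $s$ in $\IF_2[G]$.

Let $\ell\colon\IF_2[G]\to\IF_2$ be the sum of the coefficients of the three monomials of $e$. If $\mu$ is one of $x_1x_2$, $x_3x_4$, $x_5x_6$, then $s\mu$ contains exactly two of these monomials. For any other monomial $\mu$, it contains none. Hence $\ell$ vanishes on all multiples of $s$, whereas $\ell(e)=1$. This is a contradiction.
\end{proof}

\begin{para}\label{Par:Effective}
Our method gives no control of the twist $i$. Already over a field, Lemma \ref{Lem:Cramer} involves the dual $Q^\vee$ and so leaves the effective category. We do not know whether every effective motive is isomorphic to an untwisted motive $H^n(X,Y)$, even with rational coefficients.
\end{para}

\end{document}
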